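# Wilson's conjecture for Lie rings and for groups of prime exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ω-categorical Engel Lie ring is nilpotent. This settles the Lie version of Wilson's conjecture, for every Engel degree and every characteristic. It suffices to assume that the automorphism group has finitely many orbits on triples. We also prove Wilson's original conjecture for groups of prime exponent, for $n$-Engel $p$-groups with $n<2p$, for all 4-Engel groups, and for Baer groups.

## 1. Introduction

Say that a structure $M$ satisfies $(O_k)$ if $\operatorname{Aut}(M)$ has finitely many orbits on $M^k$. A countable structure is ω-categorical exactly when it satisfies $(O_k)$ for all $k$. Wilson [W] conjectured that every locally nilpotent ω-categorical group is nilpotent, and Apps [A] proposed Lie rings as an intermediate case.

### Previous results

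- Cherlin proved that ω-categorical associative nil rings are nilpotent. His hypothesis is $(O_3)$ for commutative rings [C1] and involves longer tuples in general [C2].
- The solvable case is due to Wilson [W] for groups and to d'Elbée [D2] for Lie algebras.
- D'Elbée [D1] proved that 3-Engel Lie algebras of characteristic 5 satisfying $(O_4)$ are nilpotent. He treated ω-categorical 4-Engel Lie algebras of characteristic 3 in [D2].
- The strongest Lie result is due to d'Elbée and Traustason [DT]: ω-categorical $n$-Engel Lie algebras of characteristic $p\ge n$ are nilpotent, and $(O_4)$ suffices when $p>n$.
- Wilson's conjecture is known for 3-Engel groups and for 4-Engel groups of odd exponent [D3], and for $p$-groups whose 3-generator subgroups have class less than $p$ [DT].

### New results

A Lie ring is *Engel* if for all $x,y$ some bracket $[x,y,\dots,y]$ vanishes.

**Theorem A.** *Every Engel Lie ring satisfying $(O_3)$ is nilpotent. In particular, every locally nilpotent ω-categorical Lie ring or Lie algebra is nilpotent.*

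This removes all restrictions on the Engel degree and the characteristic from [D1, D2, DT], and weakens $(O_4)$ to $(O_3)$.

A group is *Fitting* if each element has nilpotent normal closure. It is *Baer* if each cyclic subgroup is subnormal.

**Theorem B.** *A locally nilpotent group $G$ satisfying $(O_3)$ is nilpotent in each of the following cases:*

- *(a) $G$ is a Fitting group;*
- *(b) $G$ has prime exponent;*
- *(c) $G$ is an $n$-Engel $p$-group with $n<2p$;*
- *(d) $G$ is 4-Engel;*
- *(e) $G$ is a Baer group and satisfies $(O_4)$.*

Since ω-categorical groups are locally finite, local nilpotency is automatic for them in these cases. Thus **every ω-categorical group of prime exponent is nilpotent**. Theorem B contains the group results of [D3, DT] listed above. We do not settle Wilson's conjecture for arbitrary groups.

**Corollary C.** *Every associative nil ring satisfying $(O_3)$ is nilpotent.*

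The proofs have two parts. Section 2 extends Cherlin's idea of coding long paths by a few parameters, and shows that a characteristically simple counterexample has no nontrivial abelian ideal or abelian normal subgroup. Sections 3 and 4 produce one. They do so by considering all modules, definable or not, that satisfy an identity of least possible degree.

Apart from textbook facts, we use two results.

- **Zelmanov [Z].** Every $n$-Engel Lie algebra is locally nilpotent. (For ω-categorical algebras, local finiteness can replace this.)
- **Traustason [T].** Every locally nilpotent 4-Engel group is a Fitting group. This is used only for (d) and for the case $p=2$ of (c).

### Conventions

Operators act on the right, brackets are left-normed, and $\gamma_k$ denotes the $k$th term of the lower central series. *Characteristic* means invariant under all automorphisms.

If a group has finitely many orbits on a set, there are only finitely many invariant subsets, so chains of invariant subsets stabilize. We use this repeatedly. For example, an Engel Lie ring satisfying $(O_2)$ is $n$-Engel for some $n$.

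A group satisfying $(O_2)$ has finite exponent, because $(g,g^i)$ and $(g,g^j)$ lie in the same orbit only if $g^i=g^j$. The same applies to the additive group of a Lie ring.

Call a group or Lie ring *critical* if it is nontrivial and perfect, satisfies $(O_3)$, and has no proper nontrivial characteristic subgroup or ideal, respectively. The following reduction is standard [W, A].

**Lemma 1.1.** *A nonsolvable group or Lie ring satisfying $(O_3)$ has a critical section.*

*Proof.* The derived series stabilizes at a nontrivial perfect term $P$, which satisfies $(O_3)$. Factor $P$ by a maximal proper characteristic subgroup or ideal. ∎

## 2. Paths and orbits

Let $V$ be an abelian group and $R$ a subring of $\operatorname{End}(V)$ containing $1$. For $a,b\in V$, form the directed graph on $V$ with edges
$$a\rho\longrightarrow b\rho\qquad(\rho\in R).$$
Let $\operatorname{dist}(a,b,z)\in\mathbb N\cup\{\infty\}$ be the length of a shortest directed path from $0$ to $z$. Call $(V,R)$ *long* if $\operatorname{dist}$ takes infinitely many values.

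The pair $(V,R)$ is not long in either of the following situations, because $\operatorname{dist}$ is constant on orbits.

- **(N1)** Some subgroup of $\operatorname{Aut}(V)$ normalizes $R$ and has finitely many orbits on $V^3$.
- **(N2)** $V$ is an abelian normal subgroup of a group $G$ satisfying $(O_3)$, and $R$ is generated by the conjugations.

In (N2), $V$ need not be characteristic. The edge set is the subgroup of $G\times G$ generated by the pairs $(a^g,b^g)$, and this description does not mention $V$.

The next lemma is a module form of the coding in [C1], which was adapted to Lie algebras in [D1].

**Lemma 2.1.** *Suppose that for every $d$ there are elements $v_{ik},z_k\in V$ and $x_j,y_l\in R$, and maps $\mu_i:R\to V$, with all indices in $\{1,\dots,d\}$, such that*
$$v_{ik}x_j=\delta_{ij}z_k,\qquad v_{ik}\rho y_l=\delta_{kl}\mu_i(\rho)\quad(\rho\in R),\qquad z_ky_k\ne0. \tag{1}$$
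*Then $(V,R)$ is long.*

*Proof.* Put
$$a=\sum_{i=2}^d v_{i,i-1},\qquad b=\sum_{i=1}^d v_{ii},\qquad z_0=0.$$
Then $(ax_j,bx_j)=(z_{j-1},z_j)$, so $\operatorname{dist}(a,b,z_k)\le k$.

If $w=a\rho\to w'=b\rho$ is any edge and $2\le l\le d$, then
$$w'y_l=\mu_l(\rho)=wy_{l-1}.$$
A path of length $s<k$ from $0$ to $z_k$ would therefore give $z_ky_k=0\cdot y_{k-s}=0$. Hence $\operatorname{dist}(a,b,z_k)=k$ for $1\le k\le d$. ∎

We obtain (1), without any commutativity assumption, by taking second differences of a monomial of maximal degree.

**Lemma 2.2.** *Let $V\neq0$, let $\mathcal X,\mathcal U$ be nonempty subsets of $R$, and let $m\geq1$ and $\varepsilon\in\{0,1\}$. Assume that no nonzero element of $V$ is annihilated by $\mathcal U$, and that for all $x\in\mathcal X$ and $u\in\mathcal U$,*
$$(RxR)^m=0,\qquad uRu=0,\qquad x*u:=x+u+\varepsilon xu\in\mathcal X.$$
*Then $(V,R)$ is long.*

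*Proof.* Fix $d$ and take $2d$ variables ranging over $\mathcal X$. Consider expressions
$$c=v\rho_0t_1\rho_1\cdots t_D\rho_D,$$
where $v\in V$ and $\rho_i\in R$ are constants and each $t_i$ is one of the variables. If $D>2d(m-1)$, some variable occurs at least $m$ times, so $c$ vanishes on $\mathcal X^{2d}$. Choose $c$ not identically zero, with $D\ge0$ maximal. Then
$$c(Z)\rho t=0\quad\text{for all }Z\in\mathcal X^{2d},\ \rho\in R\text{ and entries }t\text{ of }Z. \tag{2}$$

Let $Z=(s_1,\dots,s_{2d})\in\mathcal X^{2d}$, and let $Z'$ result from replacing $s_i$ by $s_i*u$, where $u\in\mathcal U$. We claim that
$$\bigl(c(Z')-c(Z)\bigr)\rho s_j=-\delta_{ij}\,c(Z)\rho u. \tag{3}$$
For $j\ne i$, this follows from (2). For $j=i$, note that $c(Z')-c(Z)$ lies in $VuR$, so it is annihilated by $Ru$. Using (2) first for $Z'$ and then for $Z$, we get
$$c(Z')\rho s_i=-c(Z')\rho(1+\varepsilon s_i)u=-c(Z)\rho(1+\varepsilon s_i)u=-c(Z)\rho u.$$
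Since $c(Z)\rho s_i=0$, this proves (3).

Choose $Z=(x_1,\dots,x_d,y_1,\dots,y_d)$ with $c(Z)\neq0$, and then $u,u'\in\mathcal U$ with $c(Z)uu'\ne0$. Let a superscript $i$ indicate that $x_i$ is replaced by $x_i*u$, and a subscript $k$ that $y_k$ is replaced by $y_k*u'$. Define
$$v_{ik}=c(Z^i_k)-c(Z^i)-c(Z_k)+c(Z),$$
$$z_k=-\bigl(c(Z_k)-c(Z)\bigr)u,\qquad \mu_i(\rho)=-\bigl(c(Z^i)-c(Z)\bigr)\rho u'.$$
Applying (3) to the pairs $(Z_k,Z_k^i)$ and $(Z,Z^i)$ gives the first equation of (1). Applying it to $(Z^i,Z^i_k)$ and $(Z,Z_k)$ gives the second. Applying it to $(Z,Z_k)$ with $\rho=u$ gives $z_ky_k=c(Z)uu'\ne0$. ∎

**Proposition 2.3.** *A critical Lie ring has no nonzero abelian ideal. A critical group has no nontrivial abelian normal subgroup.*

*Proof.* Suppose that a critical Lie ring $L$ has a nonzero abelian ideal. Then $L$ is the sum of its abelian ideals. As in [D2, DT], finiteness of the number of orbits gives an integer $k$ such that each element lies in a sum of $k$ abelian ideals.

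Take $V=L$ and $\mathcal X=\operatorname{ad}L$, and let $R$ be generated by $1$ and $\mathcal X$. Let $\mathcal U$ consist of the operators $\operatorname{ad}b$ with $b$ in some abelian ideal. Then $uRu=0$ for $u\in\mathcal U$. Each $x\in\mathcal X$ lies in a sum of $k$ square-zero ideals of $R$, so $(RxR)^{k+1}=0$. An element annihilated by $\mathcal U$ is central, and the centre of $L$ is zero. Lemma 2.2 with $\varepsilon=0$ now contradicts (N1).

Suppose that a critical group $G$ has a nontrivial abelian normal subgroup $V$. Again the centre is trivial, and for some $k$ each element lies in a product of $k$ abelian normal subgroups. Let $R$ be as in (N2), and put
$$\mathcal X=\{g-1:g\in G\},\qquad \mathcal U=\{b-1:b\text{ lies in an abelian normal subgroup}\}.$$
If $b$ lies in the abelian normal subgroup $B$, then $V(b-1)R\subseteq V\cap B$, so $(b-1)R(b-1)=0$. Also $b_1\cdots b_k-1\in\sum_iR(b_i-1)R$, and $(g-1)*(b-1)=gb-1$ when $\varepsilon=1$. Thus Lemma 2.2 applies as before and contradicts (N2). ∎

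We also need the solvable case under the hypothesis $(O_3)$.

**Lemma 2.4.** *Let $V\ne0$, and let $\Gamma\le\operatorname{Aut}(V)$ have finitely many orbits on $V^3$. Let $\mathcal X\subseteq\operatorname{End}(V)$ be a set of commuting operators, normalized by $\Gamma$, with $x^n=0$ for all $x\in\mathcal X$. Then $\mathcal X$ annihilates a nonzero element of $V$.*

*Proof.* Let $R$ be generated by $1$ and $\mathcal X$. Replace $V$ by a minimal nonzero $\Gamma$-invariant $R$-submodule, and suppose that $V\mathcal X\ne0$. Let $e$ be maximal such that $Vx^e\ne0$ for some $x\in\mathcal X$, and put $\mathcal U=\{x^e:x\in\mathcal X\}$. Each element of $\mathcal U$ has square zero on $V$. By minimality, the common kernel of $\mathcal U$ is zero.

For each $d$ we can therefore choose $v\in V$ and $x_i,y_i\in\mathcal U$ with $vx_1\cdots x_dy_1\cdots y_d\ne0$. Let $v_{ik}$ be this product with $x_i$ and $y_k$ omitted, and let $z_k$ be the product with $y_k$ omitted. Let $\mu_i(\rho)$ be the product with $x_i$ replaced by $\rho$. These satisfy (1), contradicting (N1). ∎

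**Proposition 2.5.** *Under $(O_3)$, a solvable Engel Lie ring is nilpotent, and so is a solvable locally nilpotent group.*

*Proof.* The upper central series stabilizes, so it suffices to show that a nontrivial such object has nontrivial centre. Let $V$ be a minimal nontrivial characteristic ideal or subgroup. It is abelian. Suppose that it is not central, and let $A$ be the last nontrivial derived term of the Lie ring or group of operators induced on $V$.

In the Lie case put $\mathcal X=A$. In the group case put $\mathcal X=\{a-1:a\in A\}$. Here $V$ is an elementary abelian $p$-group, and the group is the direct product of its Sylow subgroups, so $A$ is a $p$-group of finite exponent. In both cases $\mathcal X$ consists of commuting operators that are nilpotent of bounded index.

By Lemma 2.4, the common kernel of $\mathcal X$ in $V$ is nontrivial. It is a characteristic ideal or subgroup, so it equals $V$. This contradicts the choice of $A$. ∎

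## 3. Lie rings

**Proposition 3.1.** *A critical $n$-Engel Lie algebra $L$ over $\mathbb F_p$ has a nonzero abelian ideal.*

*Proof.* For $m\ge1$, let $\mathcal C_m$ be the class of all $L$-modules on which
$$x^n=0,\qquad S_m(x_1,\dots,x_m):=\sum_{\sigma\in\operatorname{Sym}(m)}x_{\sigma(1)}\cdots x_{\sigma(m)}=0 \tag{4}$$
for all $x,x_i\in L$. Linearizing the Engel identity shows that the adjoint module belongs to $\mathcal C_n$. Choose $m$ minimal such that $L$ acts nontrivially on some member of $\mathcal C_m$. Then $m\ge2$.

**Step 1.** *Let $H\supseteq L$ be a Lie algebra, and let $V$ be an $H$-module satisfying (4) for all elements of $H$. Then $V^L=\{v:vL=0\}$ is an $H$-submodule.*

Let $v\in V^L$. For $u\in H$ and $x\in L$ we have $vux=v[u,x]$. Hence the subspace $vH=\{vu:u\in H\}$ is an $L$-submodule. For $x_1,\dots,x_{m-1}\in L$,
$$0=vS_m(u,x_1,\dots,x_{m-1})=vu\,S_{m-1}(x_1,\dots,x_{m-1}),$$
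because every monomial beginning with some $x_i$ annihilates $v$. Thus $vH\in\mathcal C_{m-1}$. By minimality of $m$, we get $vH\subseteq V^L$.

Now fix $0\ne a\in L$, and let $I$ be the ideal it generates.

**Step 2.** *There is a finite set $X\subseteq L$ such that, for all $V\in\mathcal C_m$ and $v\in V$, the condition $vX=0$ implies $vI=0$.*

The stabilizer of $a$ in $\operatorname{Aut}(L)$ has finitely many orbits on $L$. So there is an $s$ such that $I$ is spanned by the brackets $[a,u_1,\dots,u_j]$ with $0\le j\le s$.

Suppose the claim fails. For each finite $X$, choose $V_X\in\mathcal C_m$ and $v_X\in V_X$ annihilated by $X$ but not by one of these brackets. Take an ultrafilter on the set of finite subsets of $L$ that contains every set $\{X:X\supseteq X_0\}$. The ultraproduct $V$ of the $V_X$ is a module for the ultrapower $H\supseteq L$, and it satisfies (4). By Łoś's theorem there are $v\in V^L$, $j\le s$ and $u_i\in H$ with
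$$v[a,u_1,\dots,u_j]\ne0.$$
But by Step 1, the annihilator of $V^L$ in $H$ is an ideal, and it contains $a$. This is a contradiction.

**Step 3.** *The ideal $I$ is nilpotent.*

By Zelmanov's theorem, the subalgebra $K$ generated by $X$ is finite-dimensional. By the Poincaré–Birkhoff–Witt theorem, so is $U(K)/(x^n:x\in K)$. Engel's theorem, applied to the regular module of this algebra, gives $k$ such that $VX^k=0$ for all $V\in\mathcal C_m$.

For $V\in\mathcal C_m$, put $V_j=\{v:vI^j=0\}$, with $V_0=0$. These are submodules because $I$ is an ideal. We claim that $vX^j=0$ implies $v\in V_j$. Indeed, by induction $vX\subseteq V_{j-1}$, and Step 2 applied to $V/V_{j-1}$ gives $vI\subseteq V_{j-1}$.

Hence $VI^k=0$, so $\gamma_k(I)$ annihilates every member of $\mathcal C_m$. The common annihilator of $\mathcal C_m$ is a proper ideal of $L$. It is characteristic, since $\mathcal C_m$ is closed under twisting by automorphisms of $L$. It is therefore zero, and $\gamma_k(I)=0$.

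The last nonzero derived term of $I$ is the required abelian ideal. ∎

**Proof of Theorem A.** The ring is $n$-Engel for some $n$. If it is not solvable, it has a critical section $L$. The additive group of $L$ has finite exponent, so for some prime $p$ the characteristic ideal $\{x:px=0\}$ is nonzero. Hence $L$ is an $\mathbb F_p$-algebra, and Propositions 2.3 and 3.1 contradict each other. Thus the ring is solvable, and Proposition 2.5 applies. ∎

**Proof of Corollary C.** Such a ring $A$ has bounded nil index, so its commutator Lie ring is Engel. By Theorem A, that Lie ring is nilpotent. The characteristic ideals $\{v:vA^j=0\}$ stabilize, so it suffices to show that $A\ne0$ implies $vA=0$ for some $v\ne0$.

Let $V$ be a minimal nonzero characteristic two-sided ideal. If $VA\ne0$, let $\mathcal X$ be the last nonzero derived term of the Lie ring of right multiplications on $V$. By Lemma 2.4, the common kernel of $\mathcal X$ in $V$ is nonzero. It is a characteristic two-sided ideal, so it equals $V$, a contradiction. ∎

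## 4. Groups

Step 1 above uses linearization, which is not directly available for groups. We linearize along abelian subgroups of an ultrapower instead.

**Proposition 4.1.** *Let $p$ be odd, and let $G$ be a critical locally finite $p$-group. If $G$ has exponent $p$ or is $(2p-1)$-Engel, then $G$ has a nontrivial abelian normal subgroup.*

We fix such a $G$ until this proposition is proved. Modules are over $\mathbb F_p$. An *$n$-module* for a group $H$ is a module on which $(x-1)^n=0$ for all $x\in H$. A module is *trivial* if the action is trivial.

We write $[W,H]$ for the span of the elements $w(x-1)$, with $w\in W$ and $x\in H$. If $H$ is perfect, then $[W,H,H]=[W,H]$, because $H$ acts on $W/[W,H,H]$ through an abelian group. This also holds for $\mathbb ZH$-modules.

Fix an ultrafilter on the set of finite subgroups $Y\le G$ that contains every set $\{Y:Y\supseteq Y_0\}$. A star denotes the corresponding ultrapower, so $G\le G^*$.

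### 4.1. The least degree

**Lemma 4.2.** *If $\bar G$ is a nontrivial quotient of $G$, then $\bar G^*$ has a nontrivial elementary abelian subgroup $B$, normalized by $\bar G$, with $[B,\bar G]=B$.*

*Proof.* For each $Y$, choose a maximal abelian normal subgroup $B_Y$ of its image $\bar Y$ in $\bar G$. Since $\bar Y$ is a finite $p$-group, $B_Y$ is its own centralizer in $\bar Y$.

The ultraproduct $B_0$ of the $B_Y$ is abelian and is normalized by $\bar G$. It contains every element of $\bar G$ that centralizes it. As $\bar G$ is nontrivial and perfect, $B_1=[B_0,\bar G]$ is nontrivial and $[B_1,\bar G]=B_1$. Since $G$ has finite exponent, we may take for $B$ the last nontrivial subgroup $B_1^{p^j}$. ∎

Take $\bar G=G$. If $G$ is $(2p-1)$-Engel, then $B$ is a $(2p-1)$-module. If $G$ has exponent $p$, the law $(bx)^p=1$ shows that $1+x+\dots+x^{p-1}=(x-1)^{p-1}$ annihilates $B$.

From now on, **$n$ is the least integer such that $G$ has a nontrivial $n$-module**. Thus $2\le n<2p$.

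If $n\le p$, then $G^p$ acts trivially on a nontrivial module. So the characteristic subgroup $G^p$ is trivial, and the preceding observation gives $n<p$. If $n>p$, then $G$ does not have exponent $p$, so $G=G^p$, while $G^{p^2}=1$ by the same argument. In both cases,
$$p\nmid n.$$

Let $D=G$ if $n<p$, and let $D$ be the set of $p$th powers if $n>p$. Then $D$ generates $G$. Since there are finitely many orbits, every element is a product of boundedly many elements of $D$. Hence $D^*$ generates $G^*$. Moreover, each $h\in D^*$ satisfies
$$h^p=1,\qquad (h-1)^{p-1}=0\ \text{ on every }n\text{-module for }G^*. \tag{5}$$
For $n>p$, the second assertion follows from $(g^p-1)^{p-1}=(g-1)^{p(p-1)}$ and $p(p-1)\ge2p>n$.

### 4.2. Links and chains

A *link* for a group $H$ is an $H$-equivariant bilinear map $U\times A\to W$, written $(u,\alpha)\mapsto u\cdot\alpha$, where $A$ is an $H$-module, $U$ and $W$ are $n$-modules, and
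$$\sum_{i+j=n-1}(u\xi^i\cdot\alpha)\xi^j=0\qquad(u\in U,\ \alpha\in A,\ \xi=x-1,\ x\in H). \tag{6}$$
Products of subspaces denote linear spans.

A *chain* of length $r$ consists of an $n$-module $W_0$ and links $W_{i-1}\times A_i\to W_i$ with $W_i=W_{i-1}A_i$, for $1\le i\le r$. Given any sequence of links $W_{i-1}\times A_i\to W_i$ and a submodule $U\le W_0$, the submodules $UA_1\cdots A_i$ form a chain. We call it the chain *generated by* $U$.

**Lemma 4.3.** *For a link for $G$ with $W=UA$,*
$$[W,G]=[U,G]A=U[A,G]=[U,G][A,G].$$

*Proof.* Write $U',A',W'$ for $[U,G],[A,G],[W,G]$. We use three times that every $(n-1)$-module for $G$ is trivial.

Modulo $U'A$, identity (6) becomes $(u\cdot\alpha)\xi^{n-1}\equiv0$. Thus $W'\subseteq U'A$.

Modulo $UA'$ we have $u\xi\cdot\alpha\equiv(u\cdot\alpha)\xi$, so (6) becomes $n(u\cdot\alpha)\xi^{n-1}\equiv0$. Since $p\nmid n$, we get $W'\subseteq UA'$.

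Modulo $W'$, identity (6) becomes $u\xi^{n-1}\cdot\alpha\equiv0$. So $U/\{u:uA\subseteq W'\}$ is an $(n-1)$-module, and $U'A\subseteq W'$.

The identity $ux\cdot\alpha\xi=(u\cdot\alpha)\xi-u\xi\cdot\alpha$ now gives $UA'\subseteq W'$. Hence $W'=U'A=UA'$. Applying this result to the link $U'\times A\to W'$ gives $W'=[W',G]=U'A'$. ∎

**Lemma 4.4.** *For every $r$ there is a chain of length $r$ for $G$ with $[W_r,G]\ne0$.*

*Proof.* For $r=0$ this is the definition of $n$. Given such a chain of length $r$, let $\bar G$ be the image of $G$ in $\operatorname{GL}(W_r)$.

Take ultrapowers of the links, and pass to the chain for $G^*$ generated by $W_0^*$. Its last term $M\subseteq W_r^*$ is an $n$-module for $\bar G^*$. Every nonidentity element of $\bar G$ moves some product $w\cdot\alpha_1\cdots\alpha_r$. By Łoś's theorem, $\bar G^*$ therefore acts faithfully on $M$.

Let $B\le\bar G^*$ be as in Lemma 4.2, and let $\Delta$ be the augmentation ideal of $\mathbb F_pB$. We first show that
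$$M\Delta^n=0, \tag{7}$$
using the Dedekind–Artin argument for independence of characters.

Fix $x\in\bar G$. For $b\in B$ we have $(bx)^k=N_k(b)x^k$, where
$$N_k(b)=b\,b^{x^{-1}}\cdots b^{x^{-(k-1)}}$$
defines an endomorphism of $B$. Expanding $(bx-1)^n=0$ gives a relation in $\operatorname{End}(M)$ of the form
$$\sum_{k=0}^n e_kN_k(b)x^k=0\qquad(b\in B),$$
with $e_k\in\mathbb F_pB$ and $e_n=1$.

In any relation of this form we may replace $b$ by $b_jb$, where $b_j\in B$, and subtract the original relation multiplied on the left by $N_j(b_j)$. This multiplies $e_k$ by $N_k(b_j)-N_j(b_j)$, and so removes the $j$th term. Doing this for $j=0,\dots,n-1$ gives
$$\prod_{j=0}^{n-1}\bigl(N_n(b_j)-N_j(b_j)\bigr)=0.$$
Since $N_n(b)=N_j(b)N_{n-j}(b^{x^{-j}})$, we obtain, after renaming variables,
$$\prod_{k=1}^n\bigl(N_k(b_k)-1\bigr)=0\qquad(b_1,\dots,b_n\in B).$$

In additive notation, $N_k=1+x^{-1}+\dots+x^{-(k-1)}$. This is invertible on $B$ when $p\nmid k$, because $x$ acts unipotently. So (7) follows if $n<p$.

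If $p<n<2p$, the only exception is $N_p=(x^{-1}-1)^{p-1}$. The $G$-invariant subgroup
$$C=\{b\in B:M\Delta^{n-1}(b-1)=0\}$$
then contains the image of $N_p$ for every $x$. So $B/C$ is a $(p-1)$-module, and hence is trivial. Thus $C\supseteq[B,G]=B$, which proves (7).

Faithfulness gives $M\Delta\ne0$, so (7) implies $W_{r+1}:=M\Delta/M\Delta^2\ne0$. Define
$$M\times B\longrightarrow W_{r+1},\qquad u\cdot b=u(b-1)+M\Delta^2.$$
This map is bilinear and $G$-equivariant, and its image spans $W_{r+1}$. Write $bx-1=\xi+(b-1)x$ and expand $u(bx-1)^n=0$ modulo $M\Delta^2$. Using $\xi^n=0$ and cancelling $x$, we obtain (6).

We thus have a chain of length $r+1$ for $G$. By Lemma 4.3, $[W_{r+1},G]=M\cdot[B,G]=W_{r+1}\ne0$. ∎

The next lemma is the substitute for Step 1 of Section 3.

**Lemma 4.5.** *In every chain for $G^*$ of length $r=(p-1)^2$, the subspace $[W_r,G]$ is $G^*$-invariant.*

*Proof.* It suffices to prove invariance under a given $h\in D^*$. For $S\subseteq\mathbb Z/p$, put
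$$W_i(S)=\sum_{t\in S}[W_i,G]h^t,\qquad A_i(S)=\sum_{t\in S}[A_i,G]h^t,\qquad T_i=W_i(\mathbb Z/p).$$
Applying $h^t$ to the equalities of Lemma 4.3 and summing over $t\in S$ gives
$$W_i(S)=W_{i-1}(S)A_i=W_{i-1}A_i(S)=W_{i-1}(S)A_i(S). \tag{8}$$
For the last equality, note that the last space contains the first and is contained in the second.

We prove by induction on $k=0,\dots,p-1$ that
$$W_i(S)=T_i\quad\text{whenever }|S|\ge p-k\text{ and }k(p-1)\le i\le r.$$
The case $k=0$ is immediate. Let $k\ge1$ and $|S|=p-k$, and put $j=(k-1)(p-1)$ and $i=k(p-1)$.

As $S$ is nonempty and proper, $S\cup(S+t)$ is strictly larger than $S$ for $t=1,\dots,p-1$. The induction hypothesis and (8), applied to this union, give
$$T_{j+t}=T_{j+t-1}\bigl(A_{j+t}(S)+A_{j+t}(S+t)\bigr).$$
Expand these equations successively. By (8), every term containing a factor $A_{j+t}(S)$ lies in $W_i(S)$. Hence $T_i\subseteq W_i(S)+E$, where
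$$E=T_j\,A_{j+1}(S+1)\cdots A_{j+p-1}(S+p-1).$$
Again by (8), $E\subseteq W_i(S+t)=W_i(S)h^t$ for every $t\ne0$. By (5), the operator $\sum_{t\in\mathbb Z/p}h^{-t}=(h-1)^{p-1}$ vanishes on $W_i$. So each $w\in E$ satisfies
$$w=-\sum_{t\ne0}wh^{-t}\in W_i(S).$$
Thus $T_i=W_i(S)$. By (8), equality persists at all later indices, which completes the induction.

Taking $k=p-1$ and $S=\{0\}$ gives $[W_r,G]=T_r$, and $T_r$ is $h$-invariant. ∎

### 4.3. Conclusion

**Proof of Proposition 4.1.** Fix $1\ne a\in G$ and let $N$ be its normal closure. All chains below have length $r=(p-1)^2$, and we write $U\mathbf A$ for $UA_1\cdots A_r$.

We claim that there is a finite subgroup $Y\le G$ such that every chain for $G$ satisfies
$$[W_0,N]\mathbf A\subseteq[W_r,Y]. \tag{9}$$
The space $[W_0,N]$ is spanned by the elements $u(a^g-1)$. So if the claim fails, then for each $Y$ there is a chain containing an element of the form
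$$w_Y=u(a^g-1)\cdot\alpha_1\cdots\alpha_r\notin[W_r,Y].$$
Take the ultraproduct of these sequences of links, and pass to the chain for $G^*$ generated by its initial module. In this chain, the element $w$ represented by $(w_Y)$ has the same form, now with $g\in G^*$. By Lemmas 4.3 and 4.5,
$$w\in([W_0,G]g)\mathbf A=[W_r,G]g=[W_r,G].$$
Hence $w=\sum_{x\in Y_0}v_x(x-1)$ for some finite subgroup $Y_0\le G$ and some $v_x\in W_r$. By Łoś's theorem, $w_Y$ has such an expression for almost all $Y\supseteq Y_0$. This contradiction proves (9).

Take any chain for $G$, and define submodules $U_0=W_0$ and $U_{j+1}=[U_j,N]$. Applying (9) to the chain generated by $U_j$ gives
$$U_{j+1}\mathbf A\subseteq[U_j\mathbf A,Y].$$
For $k=|Y|$, the $k$th power of the augmentation ideal of $\mathbb F_pY$ is zero. Thus $U_k\mathbf A=0$, and so $\gamma_k(N)$ acts trivially on
$$\overline W=W_0/\{u:u\mathbf A=0\}.$$

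The elements of $G$ acting trivially on $\overline W$ for every chain form a characteristic subgroup, since chains can be twisted by automorphisms. This subgroup is proper, because Lemmas 4.3 and 4.4 provide a chain with $[W_0,G]\mathbf A=[W_r,G]\ne0$. It is therefore trivial.

Hence $\gamma_k(N)=1$, and the centre of $N$ is a nontrivial abelian normal subgroup of $G$. ∎

**Proof of Theorem B.** The group has finite exponent and is locally nilpotent, so it is locally finite.

Consider first (a), (b), and (c) with $p$ odd. These hypotheses pass to sections, and groups of exponent 2 are abelian. A critical section would have a nontrivial abelian normal subgroup: this is immediate in case (a), and follows from Proposition 4.1 in the other two cases. This is impossible by Proposition 2.3. So $G$ is solvable by Lemma 1.1, and nilpotent by Proposition 2.5.

Part (d) follows from (a) and Traustason's theorem. It includes the case $p=2$ of (c).

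For (e), fix $a\in G$ and put $N_0=G$ and $N_{i+1}=\langle a^{N_i}\rangle$. Since $\langle a\rangle$ is subnormal, some $N_s$ equals $\langle a\rangle$. Each $N_i$ is invariant under the stabilizer of $a$ in $\operatorname{Aut}(G)$, so it satisfies $(O_3)$.

Suppose that $i\ge1$ and $N_{i+1}$ is nilpotent. The $N_{i-1}$-conjugates of $N_{i+1}$ are nilpotent normal subgroups of $N_i$, and they generate it. By Fitting's theorem $N_i$ is a Fitting group, so it is nilpotent by (a). Descending induction shows that $N_1=\langle a^G\rangle$ is nilpotent. Thus $G$ is a Fitting group, and (a) applies once more. ∎
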